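\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{An FPRAS for counting knapsack solutions in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We approximate the number of solutions to a $0/1$ knapsack constraint on $n$ items, with relative error $\eps$, in randomized time $\tO(n+\eps^{-2})$.
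This improves the $\tO(n^{1.5}\eps^{-2})$ bound of Feng and Jin, and the dependence on $n$ is optimal up to logarithmic factors.
The algorithm is a dynamic program over reused samples.
\end{abstract}
\maketitle

\section{Introduction}

Counting knapsack solutions is a standard test for methods in approximate counting.
Given weights $w_1,\dots,w_n$ and a capacity $T$, the task is to find the number of vectors $x\in\{0,1\}^n$ with $\sum_i w_ix_i\le T$.
Computing this number exactly is \#\textbf{P}-hard.

It is known how to approximate the number in polynomial time, but the right polynomial has been unknown.
After a subexponential algorithm by Dyer, Frieze, Kannan, Kapoor, Perkovic, and Vazirani~\cite{DFK93}, Morris and Sinclair~\cite{MS04} found the first fully polynomial-time randomized approximation scheme (FPRAS), using a Markov chain.
Dyer~\cite{Dye03} combined dynamic programming with rejection sampling to reach time $\tO(n^{2.5}+n^2\eps^{-2})$.
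Deterministic schemes followed, with running times $\tO(n^3\eps^{-1})$~\cite{GKM11,SVV12} and $\tO(n^{2.5}\eps^{-1.5})$~\cite{GMW18}.
Feng and Jin~\cite{FJ25} went below quadratic time with an $\tO(n^{1.5}\eps^{-2})$ algorithm.
To our knowledge this is the best bound in terms of $n$, and it left open whether near-linear time is possible.
For comparison, the optimization version of knapsack can be approximated in time $\tO(n+\eps^{-2})$~\cite{CLMZ24,Mao24}.

Monte Carlo methods face two difficulties here.
First, a random candidate has $n$ coordinates, so $\eps^{-2}$ candidates already cost $n\eps^{-2}$.
Second, candidates that are easy to draw are rarely useful.
For example, when all weights are equal, a typical solution has one of a few sizes next to the threshold, and a product distribution may hit these sizes with probability only $O(n^{-1/2})$.
We overcome both difficulties, and show that counting can be done within the time bound known for optimization.

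\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given non-negative integers $w_1,\dots,w_n,T$ and $\eps\in(0,1)$, outputs a $(1\pm\eps)$-approximation to $|\{x\in\{0,1\}^n:\sum_iw_ix_i\le T\}|$ with probability at least $3/4$.
It runs in time $\tO(n+\eps^{-2})$, where $\tO$ hides $\mathrm{polylog}(n/\eps)$ factors.
\end{theorem}

We use the word RAM in which an input integer fits in a word. The bit complexity is larger by a factor $O(\log T)$ once overweight items are discarded.
Theorem~\ref{thm:main} gives near-linear time for every $\eps\ge n^{-1/2}$, and up to logarithms this is the time needed to read the input.
We have not optimized the logarithmic factors, which are large.
For $\eps$ much smaller than $n^{-3}$, the deterministic scheme of \cite{GKM11,SVV12} remains faster.

Our starting point is the FPRAS of Feng and Guo~\cite{FG24} for two terminal reliability in directed acyclic graphs, which builds on the \#NFA algorithm of Arenas, Croquevielle, Jayaram, and Riveros~\cite{ACJR21}.
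Their dynamic program stores a pool of samples for each subproblem, and every later request is served from that same pool.
This reuse turns exponential time into polynomial time.
We apply it to a problem that is already polynomial, in order to remove the cost of writing down samples.
Small subproblems receive very few distinct samples, and larger subproblems reuse each of them many times.
The outcome is the following statement, which does not involve the knapsack constraint. We write $w(x)=\sum_iw_ix_i$.

\begin{theorem}\label{thm:pool}
Let $n\ge2$ and let $M\ge 8n$ be a power of two.
Let $\nu$ be a product distribution on $\{0,1\}^V$, where $|V|\le n$, whose marginals are multiples of $1/M$ in $(0,1)$, and let $(w_i)_{i\in V}$ be integers.
There is a randomized algorithm that implicitly defines $X(0),\dots,X(M-1)\in\{0,1\}^V$ and lists all the values $w(X(j))$ and $\nu(X(j))$, using $O(M\log^2n)$ arithmetic operations.
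For every $f:\{0,1\}^V\to\mathbb{R}$, the average $\frac1M\sum_jf(X(j))$ has mean $\Ex_\nu f$ and variance at most $\frac{3\lceil\log_2n\rceil}{M}\Var_\nu f$.
\end{theorem}

Thus each sample costs $O(\log^2 n)$ rather than $n$, and the variance is within a logarithmic factor of that of independent samples.

The analysis in \cite{FG24} handles reuse by a union bound over all queries and a coupling with perfect samples.
That costs polynomial factors, so we bound second moments instead, as Meel and de Colnet~\cite{MdC26} do for context-free languages.
Several other ingredients have known origins.
Our way of merging two pools is a form of Latin hypercube sampling~\cite{MBC79,Ste87,Owe97}.
Averaging over all combinations of independent pools is a product-form estimator~\cite{KCJ22}.
Exponential tilting is classical~\cite{Sie76}, and random partitions of the items appear in \cite{Bri17,FJ25}.
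Our last step combines the rejection sampling of \cite{Dye03} with the rounding of cumulative counts in \cite{GKM11,GMW18}.
Lemma~\ref{lem:noise} is a simple form of hypercontractivity for global functions~\cite{KLLM24,KLM23}, which we prove directly by symmetrization (cf.~\cite[Section 10.4]{OD14}).

We do not know whether the term $\eps^{-2}$ is necessary.
It also remains open whether a deterministic algorithm can run in near-linear time.

\subsection{Algorithm overview}
Let $\pi$ be the uniform distribution on solutions.
The algorithm is importance sampling from a product distribution $\nu$, and it has three steps.

We first choose $\nu$.
The natural candidate includes item $i$ with probability $1/(1+e^{\lambda w_i})$, where $\lambda$ optimizes the Chernoff bound.
We show that this bound is always tight up to a factor $O(n\log n)$.
Hence the density of $\pi$ is $\tO(n)$, and Theorem~\ref{thm:pool} already suggests a running time of $\tO(n\eps^{-2})$.

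To do better, we split the items at random into polylogarithmically many blocks.
We build a pool of $M=\tO(n+\eps^{-2})$ samples for each block, and average over \emph{all} ways of taking one sample from each pool.
The part of the variance that involves two or more blocks is then $\tO(n/M^2)$, which is small enough.
The remaining part depends on how far the marginal of $\pi$ on one block is from that of $\nu$.
For the natural candidate this can be far, because a few slightly lighter items may be much more popular under $\pi$ than their weights suggest.
We therefore group the items by weight and raise the probability of the $h$th lightest item in each group by about $1/h$.
An exchange argument shows that no set of items is then much more popular under $\pi$ than under $\nu$, once a negligible set of solutions is ignored.
Hypercontractivity turns this into a constant bound for a random block.

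The pool for a block is built bottom-up.
We begin with one pool per item, and in each round we pair up the pools at random and merge each pair.
Both pools keep their distributions exactly, so the only errors come from interactions between the two.
When there are $t$ pools, two given pools are paired with probability about $1/t$.
So it is enough to use about $M/t$ random choices in each merge, and a whole round costs $\tO(M)$.

Finally, we need the average over all combinations of samples.
This is again a knapsack problem, but with only polylogarithmically many variables.
Moreover, the logarithms of the importance weights in a pool lie in an interval of length $\tO(\sqrt n)$.
So each pool can be rounded to $\tO(\sqrt n)$ values, naive convolution takes time $\tO(n)$, and $O(\eps^{-2})$ cheap trials correct the rounding error.

\section{Preliminaries}

\subsection{The problem}
An item heavier than $T$ can be deleted, and an item of weight zero doubles the count.
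After sorting, we may assume that $n\ge2$ and $1\le w_1\le\dots\le w_n\le T$.
We identify $x\in\{0,1\}^n$ with a subset of $[n]$, and let
\[
 \Omega:=\{x:w(x)\le T\},\qquad Z:=|\Omega|.
\]
For $\lambda\ge0$, let $\mu_\lambda$ be the product distribution with marginals $q_i:=1/(1+e^{\lambda w_i})\le 1/2$. Then
\begin{equation}\label{eq:tilt}
 \mu_\lambda(x)=\frac{e^{\lambda(T-w(x))}}{\Phi(\lambda)},\qquad\text{where}\quad \Phi(\lambda):=e^{\lambda T}\prod_{i=1}^n(1+e^{-\lambda w_i}).
\end{equation}
In particular, $\mu_\lambda(x)\ge1/\Phi(\lambda)$ for $x\in\Omega$, and $\mu_\lambda(x)\le 1/\Phi(\lambda)$ for $x\notin\Omega$.

The main text treats arithmetic on probabilities as exact. Appendix~\ref{app:num} explains why $O(\log(n/\eps))$ bits suffice.

\subsection{Orthogonal decompositions}
For a measure $\nu$ and a function $f$, write $\nu(f)=\sum_x\nu(x)f(x)$.
Every function $F$ on a finite product probability space has a unique decomposition $F=\sum_IF_I$, in which $F_I$ depends only on the coordinates in $I$ and has mean zero in each of them~\cite[Section 8.3]{OD14}.
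The components are orthogonal, and $\norm{\cdot}$ denotes the $L^2$ norm.
For the product distribution on $\{0,1\}^n$ with marginals $r_i$, the components are $\widehat F(U)\prod_{i\in U}\chi_i$, where
\[
 \chi_i(x):=\frac{x_i-r_i}{\sqrt{r_i(1-r_i)}},\qquad \widehat F(U):=\Ex\Big[F\prod_{i\in U}\chi_i\Big].
\]

\begin{fact}[Bonami~\cite{Bon70}; see {\cite[Chapter 9]{OD14}}]\label{fact:bonami}
For the uniform distribution on $\{0,1\}^m$, every real function $f$ and every $\tau\in[0,1]$ satisfy
$\sum_U\tau^{|U|}\widehat f(U)^2\le\big(\Ex|f|^{1+\tau}\big)^{2/(1+\tau)}$.
\end{fact}

We also use two standard tail bounds~\cite[Chapter 4]{MU17}.
If $Y$ is a sum of independent Bernoulli variables and $u\ge6\Ex Y$, then $\Pr[Y\ge u]\le2^{-u}$.
If $Y$ is a sum of at most $n$ independent variables, each in an interval of length $c$, then $\Pr[|Y-\Ex Y|\ge s]\le2e^{-2s^2/(nc^2)}$.

\subsection{Random estimates of distributions}
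\begin{definition}
Let $\nu$ be a distribution with full support on a finite set.
A random distribution $\hat\nu$ on this set is a \emph{$\gamma$-estimate} of $\nu$ if $\Ex\hat\nu(f)=\nu(f)$ and $\Var\hat\nu(f)\le\gamma\Var_\nu f$ for all $f$.
\end{definition}

\begin{lemma}\label{lem:tensor}
Let $\hat\nu_1,\dots,\hat\nu_m$ be independent $\gamma$-estimates of $\nu_1,\dots,\nu_m$, and let $\hat\nu$ and $\nu$ be the two product distributions.
Then every $F$ satisfies $\Ex\hat\nu(F)=\nu(F)$ and
\[
 \Var\hat\nu(F)\le\sum_{\emptyset\ne I\subseteq[m]}\gamma^{|I|}\norm{F_I}^2 .
\]
\end{lemma}
\begin{proof}
On the functions with $\nu_j$-mean zero, the symmetric form $(f,f')\mapsto\Ex[\hat\nu_j(f)\hat\nu_j(f')]$ has eigenvalues in $[0,\gamma]$.
Take an orthonormal eigenbasis $e_{j,1},e_{j,2},\dots$ and add $e_{j,0}=1$.
For fixed $j$, the random variables $\hat\nu_j(e_{j,a})$ are pairwise orthogonal.
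The one with $a=0$ equals $1$, and the others have mean zero and second moment at most $\gamma$.
By independence, the products $\prod_j\hat\nu_j(e_{j,a_j})$ are also pairwise orthogonal, with second moments at most $\gamma^{|\{j:a_j\ne0\}|}$.
Expanding $F$ in the product basis proves the lemma.
\end{proof}

\section{The algorithm}

\subsection{The framework}
Set
\begin{equation}\label{eq:params}
 L:=\lceil\log_2(n/\eps)\rceil+10,\qquad k:=80L^4,\qquad \Lambda:=2L^2\sqrt n,
\end{equation}
and let $M$ be the least power of two with $M\ge10^7L^5(n+\eps^{-2})$.
A \emph{list} is a finite sequence of \emph{atoms}, each with an integer position and a positive mass.
For a list $\eta$, let $\eta(\le y)$ be the mass at positions at most $y$.
The convolution $\eta*\eta'$ has one atom for each pair of atoms, with positions added and masses multiplied.

Algorithm~\ref{alg:main} is the main algorithm.
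We write $\nu_b$ for the marginal of $\nu$ on the block $V_b$.

\begin{algorithm}[ht]
\caption{An FPRAS for counting knapsack solutions}\label{alg:main}
\KwIn{weights $w_1\le\dots\le w_n\le T$ and $\eps\in(0,1)$}
compute the product distribution $\nu$ of Section~\ref{sec:proposal}\;
put each item into one of the blocks $V_1,\dots,V_k$, uniformly and independently\;
\For{$b$ from $1$ to $k$}{
 $X_b\gets\textsf{Sample}(V_b)$, using fresh randomness\;
 let $\eta_b$ have, for each $0\le j<M$, an atom of mass $\frac1{M\nu_b(X_b(j))}$ at position $w(X_b(j))$\;
 \lIf{two masses in $\eta_b$ have ratio greater than $e^{3\Lambda}$}{\Return $0$}\label{line:abort}
}
\Return $\textsf{ApproxCount}(\eta_1,\dots,\eta_k)$\;
\end{algorithm}

\subsection{Choosing the distribution}\label{sec:proposal}
By bisection we find $\lambda\ge0$ with
\begin{equation}\label{eq:lambda}
 \Phi(\lambda)\le e^2\min_{\lambda'\ge0}\Phi(\lambda').
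\end{equation}
This takes time $\tO(n)$; see Appendix~\ref{app:num}. Let $q_i$ be the marginals of $\mu:=\mu_\lambda$.

The \emph{class} of item $i$ is $\min\{\lfloor\lambda w_i\rfloor,L\}$.
There are at most $L+1$ classes, and each is an interval of $[n]$.
Let $P_i$ be the set of items $j\le i$ in the class of $i$, and let $h_i:=|P_i|$.
Choose a multiple $r_i$ of $1/M$ with
\begin{equation}\label{eq:r}
 q_i+\frac1{L^2h_i}\le r_i\le q_i+\frac1{L^2h_i}+\frac2M .
\end{equation}
The distribution $\nu$ is the product distribution with marginals $r_i$.
Since $\sum_i1/h_i\le(L+1)(1+\ln n)\le L^2$, we have
\begin{equation}\label{eq:rbounds}
 \frac1{nL^2}\le r_i\le\frac23,\qquad \sum_i(r_i-q_i)\le2 .
\end{equation}

\subsection{Generating samples}
A \emph{pool} on a set $V$ of items is a map $X:\ZZ_M\to\{0,1\}^V$.
We never store its vectors.
We divide $\{0,\dots,M-1\}$ into \emph{runs}, which are intervals on which $X$ is constant.
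For each run we store its length, the weight of its vector, and the probability of its vector under the marginal of $\nu$ on $V$.
When two pools on disjoint sets are combined, weights add and probabilities multiply.

Let $t$ divide $M$ and put $N=M/t$.
Cut $\ZZ_M$ into $N$ consecutive cells of length $t$, so that an index is a pair $(a,c)\in[N]\times\ZZ_t$.
A \emph{$t$-shuffle} is the random bijection
\[
 \sigma(a,c):=(\alpha(a),\,c+\beta_a),
\]
where $\alpha$ is a uniform permutation of $[N]$, each $\beta_a$ is uniform in $\ZZ_t$, and all of these are independent.
So $\sigma$ permutes the cells and rotates each of them.

\begin{algorithm}[ht]
\caption{$\textsf{Sample}(V)$}\label{alg:sample}
for each $i\in V$, create the pool on $\{i\}$ given by $j\mapsto\one[j<r_iM]$\;
add pools on the empty set until the number $t$ of pools is the least power of two that is at least $\max\{1,|V|\}$\;
\While{$t>1$}{
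 pair up the $t$ pools by a uniformly random perfect matching\;
 \For{each pair $(X,Y)$}{
  draw an independent $t$-shuffle $\sigma$\;
  replace $X$ and $Y$ by the pool $j\mapsto(X(j),Y(\sigma(j)))$\;
 }
 $t\gets t/2$\;
}
\Return the remaining pool\;
\end{algorithm}

A run of length $\ell$ is one sample that is reused $\ell$ times.
Later shuffles cut it into pieces and combine the pieces with different partners.

\subsection{Approximate counting}
The subroutine \textsf{ApproxCount} estimates $(\eta_1*\dots*\eta_k)(\le T)$.
It uses the following operation $\textsf{Coarsen}(\eta)$.
Sort the atoms by position, and let $C_j$ be the total mass of the first $j$ atoms.
Start a \emph{group} at the first unused atom $j$, and put into it all atoms $j'\ge j$ with $C_{j'}\le(1+1/k)C_j$.
Repeat until all atoms are used.
Replace each group by one atom, which has the total mass of the group and the position of its first atom.

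Each atom built in Algorithm~\ref{alg:count} can be \emph{traced} back to atoms of the input lists.
From an atom made by \textsf{Coarsen}, we move to a member of its group, chosen with probability proportional to mass.
From an atom of a convolution, we move to both of its factors and continue independently.

\begin{algorithm}[ht]
\caption{$\textsf{ApproxCount}(\eta_1,\dots,\eta_k)$}\label{alg:count}
$\xi_b\gets\textsf{Coarsen}(\eta_b)$ for all $b\in[k]$, and $\zeta_1\gets\xi_1$\;
\lFor{$b$ from $2$ to $k$}{$\zeta_b\gets\textsf{Coarsen}(\zeta_{b-1}*\xi_b)$}
$\widehat W\gets\zeta_k(\le T)$; \textbf{if} $\widehat W=0$ \textbf{then} \Return $0$\;
\For{each of $R:=\lceil12000/\eps^2\rceil$ independent trials}{
 draw an atom of $\zeta_k$ at a position at most $T$, with probability proportional to mass\;
 trace it to one atom of each of $\eta_1,\dots,\eta_k$\;
 accept if the positions of these $k$ atoms sum to at most $T$\;
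}
\Return $\widehat W$ times the fraction of accepted trials\;
\end{algorithm}

\section{Analysis}
We treat the two subroutines first, then the distribution $\nu$, and then the whole algorithm.

\subsection{Analysis of \textsf{Sample}}
We start with one merge.
The calculation for the permutation $\alpha$ below is due to Hoeffding~\cite{Hoe51}.

\begin{lemma}\label{lem:shuffle}
Let $\sigma$ be a $t$-shuffle with $N=M/t\ge2$.
The uniform distribution on $\{(j,\sigma(j)):j\in\ZZ_M\}$ is a $\frac1{N-1}$-estimate of the uniform distribution on $\ZZ_M^2$, and both of its marginals are always uniform.
\end{lemma}
\begin{proof}
The marginals are uniform because $\sigma$ is a bijection.
Fix $f$ and let $Y=\frac1M\sum_jf(j,\sigma(j))$.
Each $\sigma(j)$ is uniform, so $\Ex Y$ is the mean of $f$.

Subtracting a function of one coordinate from $f$ changes $Y$ by a constant.
So we may replace $f$ by its component $f_{\{1,2\}}$, whose squared norm is at most the variance of $f$.
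Now all row and column sums of $f$ vanish.
Let $\bar f(a,a')$ be the average of $f$ over the product of the cells $a$ and $a'$.
Its row and column sums vanish too.

Given $\alpha$, the variable $Y$ is an average of $N$ independent terms, one for each cell $a$.
The $a$th term has mean $\bar f(a,\alpha(a))$.
By Jensen's inequality, its second moment is at most the average of $f^2$ over the product of the cells $a$ and $\alpha(a)$.
Hence
\[
 \Ex\Var(Y\mid\alpha)\le\frac{\norm f^2-\norm{\bar f}^2}N .
\]
The vanishing sums give $\sum_{b\ne a,\,b'\ne a'}\bar f(b,b')=\bar f(a,a')$. Therefore
\[
 \Ex\big[\Ex[Y\mid\alpha]^2\big]
 =\frac1{N^2}\Big(\frac1N+\frac1{N(N-1)}\Big)\sum_{a,a'}\bar f(a,a')^2=\frac{\norm{\bar f}^2}{N-1}.
\]
Adding the two displays gives $\Var Y\le\norm f^2/(N-1)$.
\end{proof}

Next consider one round.
Fix $f:\{0,1\}^V\to\mathbb R$.
If the current pools are $X_1,\dots,X_t$, define
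\[
 A_t(f):=\Ex f\big(X_1(j_1),\dots,X_t(j_t)\big),
\]
where the expectation is over independent uniform indices $j_1,\dots,j_t$ only.

\begin{lemma}\label{lem:round}
Suppose that $2\le t\le M/4$. Conditional on the $t$ current pools,
\[
 \Ex A_{t/2}(f)=A_t(f),\qquad \Var A_{t/2}(f)\le\frac3M\,A_t(f^2).
\]
\end{lemma}
\begin{proof}
Let $F(j_1,\dots,j_t)=f(X_1(j_1),\dots,X_t(j_t))$, and decompose $F=\sum_{U\subseteq[t]}F_U$ under the uniform distribution.
Fix the matching for now.
Then $A_{t/2}(f)$ is the integral of $F$ against a product of $t/2$ independent distributions as in Lemma~\ref{lem:shuffle}, one for each pair.

If $U$ contains exactly one member of some pair, then $F_U$ integrates to zero, because that member has a uniform marginal and is independent of the other pairs.
Each remaining $U$ is a union of pairs, and these $F_U$ form an orthogonal decomposition with the pairs as coordinates.
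By Lemmas~\ref{lem:tensor} and~\ref{lem:shuffle}, the conditional mean is $A_t(f)$ and the conditional variance is at most
\[
 \sum_{U\text{ a non-empty union of pairs}}(N-1)^{-|U|/2}\norm{F_U}^2,\qquad N=M/t\ge4 .
\]

Now average over the matching.
For $1\le s<t/2$, a fixed set of size $2s$ is a union of pairs with probability
\[
 \binom{t/2}s\Big/\binom t{2s}\le 1\Big/\binom{t/2}s\le\frac2t ,
\]
where we used $\binom t{2s}\ge\binom{t/2}s^2$.
For $U=[t]$, we have $(N-1)^{-t/2}\le\frac{3^{1-t/2}}{N-1}\le\frac2{t(N-1)}$.
So the expected coefficient of every $\norm{F_U}^2$ is at most $\frac2{t(N-1)}\le\frac3M$.
Finally, $\sum_U\norm{F_U}^2=A_t(f^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pool}]
Run Algorithm~\ref{alg:sample}.
There are at most $\lceil\log_2n\rceil$ rounds, and always $t\le2n\le M/4$.
The initial pools have exactly the right marginals, so initially $A_t(f)=\nu(f)$ for all $f$.
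At the end, $A_1(f)=\frac1M\sum_jf(X(j))$.
By Lemma~\ref{lem:round}, both $A_t(f)$ and $A_t(f^2)$ are martingales over the rounds.
Hence every increment of $A_t(f)$ has second moment at most $3\nu(f^2)/M$.
The increments are orthogonal, so applying this to $f-\nu(f)$ gives the variance bound.

For the running time, initially there are at most $4n\le M$ runs in total.
Composing a pool with a $t$-shuffle creates at most $2M/t$ new runs, since we cut once at each cell boundary and once inside each cell.
Overlaying two pools gives at most the sum of their numbers of runs.
So each round adds at most $M$ runs in total, and there are never more than $O(M\log n)$ runs.
Cutting, rearranging and overlaying the sequences of runs take linear time.
Summing over the rounds gives $O(M\log^2n)$.
\end{proof}

\subsection{Analysis of \textsf{ApproxCount}}
\begin{lemma}\label{lem:count}
Suppose that each list $\eta_b$ has $M$ atoms, and that its total mass is at most $e^\Gamma$ times its least mass, where $\Gamma\ge1$.
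Let $W=(\eta_1*\dots*\eta_k)(\le T)$.
With probability at least $0.99$, Algorithm~\ref{alg:count} returns a value in $(1\pm\eps/4)W$.
Its running time is $O(kM+k^4\Gamma^2+k\eps^{-2})$, up to a factor $O(\log(kM\Gamma))$.
\end{lemma}
\begin{proof}
Let $\xi=\textsf{Coarsen}(\eta)$. For every $y$,
\begin{equation}\label{eq:coarsen}
 \eta(\le y)\le\xi(\le y)\le(1+1/k)\,\eta(\le y).
\end{equation}
The first inequality holds because mass only moves to smaller positions.
For the second, let $j$ be the last atom that starts a group and has position at most $y$.
Then $\xi(\le y)\le(1+1/k)C_j$ and $C_j\le\eta(\le y)$. If there is no such $j$, both sides vanish.
Inequalities of the form \eqref{eq:coarsen} are preserved by convolution with any list.
There are $2k-1$ calls to \textsf{Coarsen}, so
\[
 W\le\widehat W\le(1+1/k)^{2k-1}W\le e^2W .
\]

Consider a tuple consisting of one atom from each $\eta_b$, with mass equal to the product of their masses.
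Following the groups sends this tuple to a unique atom of $\zeta_k$, whose position is at most the sum of the positions in the tuple.
The mass of an atom of $\zeta_k$ is the total mass of the tuples sent to it, and tracing picks one of them with probability proportional to mass.
So a trial draws a tuple, proportionally to mass, from a set of total mass $\widehat W$ that contains all tuples with sum at most $T$.
It accepts with probability $W/\widehat W\ge e^{-2}$.
By Chebyshev's inequality, the relative error exceeds $\eps/4$ with probability at most $16e^2/(R\eps^2)\le0.01$.
If $\widehat W=0$, then $W=0$ and the output is exact.

Between the first atoms of consecutive groups, $C_j$ grows by a factor greater than $1+1/k$.
Coarsening keeps the total mass and does not decrease the least mass.
Hence $\xi_b$ has $O(k\Gamma)$ atoms.
Likewise, the ratio of total to least mass in $\zeta_{b-1}*\xi_b$ is at most $e^{k\Gamma}$, so $\zeta_b$ has $O(k^2\Gamma)$ atoms.
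Each of the $k-1$ convolutions therefore has $O(k^3\Gamma^2)$ atoms.
After we sort and store prefix sums within each group, a trial needs $O(k)$ binary searches.
\end{proof}

\subsection{Analysis of the distribution $\nu$}
The first lemma says that the Chernoff bound $Z\le\Phi(\lambda)$ loses at most a near-linear factor.

\begin{lemma}\label{lem:chernoff}
We have $\min_{\lambda'\ge0}\Phi(\lambda')\le16\,n\ln n\cdot Z$.
\end{lemma}
\begin{proof}
If $\mu_0(\Omega)\ge1/2$, then $\Phi(0)=2^n\le2Z$.
Otherwise, since $\mu_{\lambda'}(\Omega)\to1$ as $\lambda'\to\infty$, there is a parameter with $\mu_{\lambda'}(\Omega)=1/2$.
In this proof only, call this parameter $\lambda$, and let $q_i$ be the corresponding marginals.
Draw $x\sim\mu_\lambda$, and put $S=w(x)$, $D=\Ex|S-T|$ and $p=Z/\Phi(\lambda)$.
We show that $p\ge1/(16n\ln n)$.

By \eqref{eq:tilt} and Jensen's inequality,
\[
 p=\tfrac12\Ex\big[e^{-\lambda(T-S)}\mid S\le T\big]\ge\tfrac12e^{-2\lambda D}.
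\]
If $\lambda D\le1$, then $p\ge1/15$, which suffices. So assume that $\lambda D>1$.

Since $\Pr[S>T]=1/2$,
\[
 \frac D2=\Ex\big[(S-T)(\one[S>T]-\tfrac12)\big]=\sum_iw_i\Cov(x_i,\one[S>T]).
\]
The $i$th covariance equals $q_i(1-q_i)\Pr[T-w_i<S-w_ix_i\le T]$.
This is at most the probability of the set
\[
 E_i:=\{x:x_i=1,\ T<w(x)\le T+w_i\}.
\]
Removing item $i$ maps $E_i$ injectively into $\Omega$, and every $x\in E_i$ has $\mu_\lambda(x)\le1/\Phi(\lambda)$.
So $\mu_\lambda(E_i)\le p$.
Also $\mu_\lambda(E_i)\le q_i\le e^{-\lambda w_i}$.

For every $u\ge0$ we have $u\min\{p,e^{-u}\}\le p(1+\ln(1/p))$.
This is clear for $u\le\ln(1/p)$, and for larger $u$ it holds because $(1+u)e^{-u}$ is decreasing.
Thus
\[
 \frac12<\frac{\lambda D}2\le\sum_i\lambda w_i\min\{p,e^{-\lambda w_i}\}\le np\,(1+\ln(1/p)).
\]
The right side is increasing in $p\in(0,1]$, and for $n\ge2$ it is at most $1/2$ at $p=1/(16n\ln n)$.
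The claim follows.
\end{proof}

Return to the parameter $\lambda$ in \eqref{eq:lambda}, so that $\Phi(\lambda)\le120nL\,Z$.
Put $u_i:=36h_iq_i+3L$.
Call $x$ \emph{typical} if $|x\cap P_i|\le u_i$ for all $i$, and let $\Omega^*$ be the set of typical solutions.
Define
\[
 g(x):=\frac{\one[x\in\Omega^*]}{Z\,\nu(x)},\qquad g'(x):=\frac{\one[x\in\Omega\setminus\Omega^*]}{Z\,\nu(x)} .
\]
These functions are used only in the analysis. Note that $\nu(g)+\nu(g')=1$.

\begin{lemma}\label{lem:density}
We have $\nu(g')\le\eps/1000$ and $0\le g\le G$, where $G:=2^{16}nL\le2^{3L}$.
\end{lemma}
\begin{proof}
For $x\in\Omega$, equation \eqref{eq:tilt} gives $1/Z\le120nL\,\mu(x)$.
Since $q_i\le r_i$, the bounds \eqref{eq:rbounds} give
\[
 \frac{\mu(x)}{\nu(x)}\le\prod_i\frac{1-q_i}{1-r_i}\le\exp\Big(3\sum_i(r_i-q_i)\Big)\le e^6 .
\]
So $g\le120e^6nL\le G$. The bound $G\le2^{3L}$ follows from $2^L\ge2^{10}n$.

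Let $i$ have class $c$.
Every $j\in P_i$ has $q_j\le e^{-c}$.
If $c<L$, then $e^{-c}\le2e\,q_i\le6q_i$, and if $c=L$, then $h_ie^{-c}\le1$.
In both cases $\Ex_\mu|x\cap P_i|\le6h_iq_i+1\le u_i/6$.
Hence $\mu(|x\cap P_i|>u_i)\le2^{-3L}$.
By a union bound and $2^L\ge2^{10}n/\eps$,
\[
 \nu(g')=\frac{|\Omega\setminus\Omega^*|}Z\le120nL\cdot n2^{-3L}\le\frac\eps{1000}.\qedhere
\]
\end{proof}

The next lemma is the reason for the term $1/(L^2h_i)$ in \eqref{eq:r}.

\begin{lemma}\label{lem:spread}
Let $K:=12L^3$. For every $A\subseteq[n]$,
\[
 \frac{|\{x\in\Omega^*:A\subseteq x\}|}Z\le\prod_{i\in A}Kr_i .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:r}, $u_i/h_i=36q_i+3L/h_i\le3L^3r_i$, so $Kr_i\ge4u_i/h_i$.
If $h_i<4u_i$, then $Kr_i>1$, and removing $i$ from $A$ only strengthens the claim.
So assume that $h_i\ge4u_i$ for all $i\in A$.

We count pairs $(x,\phi)$, where $x\in\Omega^*$ contains $A$, and $\phi$ is an injective map on $A$ with $\phi(i)\in P_i\setminus x$ for all $i\in A$.
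Fix $x$ and choose the values $\phi(i)$ in increasing order of $i$.
At most $u_i$ elements of $P_i$ lie in $x$.
At most $|A\cap P_i|\le u_i$ further elements of $P_i$ have already been chosen.
So each $x$ is in at least $\prod_{i\in A}(h_i/2)$ pairs.

Map a pair to $y=(x\setminus A)\cup\phi(A)$.
Each item is replaced by one that is no heavier, so $y\in\Omega$.
Also, $y$ and $\phi$ determine $x$.
Given $y$, we recover the values $\phi(i)$ in decreasing order of $i$.
The value $\phi(i)$ lies in
\[
 \big(y\setminus\{\phi(i'):i'\in A,\ i'>i\}\big)\cap P_i ,
\]
and this set is determined by $y$ and the values already recovered.
It consists of $(x\setminus A)\cap P_i$ and $\phi(A\cap P_i)$, so its size is $|x\cap P_i|\le u_i$.
Hence at most $\prod_{i\in A}u_i$ pairs map to each $y$.

Comparing the two counts bounds the left side by $\prod_{i\in A}(2u_i/h_i)\le\prod_{i\in A}Kr_i$.
\end{proof}

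We can now bound the part of $g$ that is visible to one random block.

\begin{lemma}\label{lem:noise}
The Fourier coefficients of $g$ with respect to $\nu$ satisfy
$\sum_{U\subseteq[n]}k^{-|U|}\,\widehat g(U)^2\le2$.
\end{lemma}
\begin{proof}
Draw $x,x'\sim\nu$ independently.
Let $J=\{i:x_i\ne x'_i\}$, and let $z$ be the common restriction of $x$ and $x'$ to $[n]\setminus J$.
Given $(J,z)$, the restriction of $x$ to $J$ is uniform.
Let $g_{J,z}$ be the corresponding restriction of $g$, and let $m=m(J,z)$ be its mean.
Let $\widehat g_{J,z}(U)$ be its Fourier coefficients for the uniform distribution, taken to be zero if $U\not\subseteq J$.
Put
\[
 \Delta_U:=\one[U\subseteq J]\prod_{i\in U}\big(r_i(1-r_i)\big)^{-1/2}.
\]
We have $\Ex\chi_i(x')=0$ and $\chi_i(x)-\chi_i(x')=\one[i\in J](2x_i-1)/\sqrt{r_i(1-r_i)}$. Therefore
\[
 \widehat g(U)=\Ex\Big[g(x)\prod_{i\in U}\big(\chi_i(x)-\chi_i(x')\big)\Big]=\Ex\big[\Delta_U\,\widehat g_{J,z}(U)\big].
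\]
If $m=0$, then $g_{J,z}=0$. With the convention $0/0=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
 \widehat g(U)^2\le\Ex[m\Delta_U^2]\cdot\Ex\big[\widehat g_{J,z}(U)^2/m\big].
\end{equation}

For the first factor, note that $\Ex[m\Delta_U^2]=\Ex[g(x)\Delta_U^2]$.
Averaging over $x'$, and then using $r_i\le2/3$ and Lemma~\ref{lem:spread}, we get
\[
 \Ex[m\Delta_U^2]=\Ex\Big[g(x)\prod_{i\in U}\Big(\frac{x_i}{r_i}+\frac{1-x_i}{1-r_i}\Big)\Big]
 \le\sum_{A\subseteq U}3^{|U\setminus A|}\,\frac{\Ex\big[g(x)\one[A\subseteq x]\big]}{\prod_{i\in A}r_i}\le(K+3)^{|U|}.
\]

For the second factor, let $\tau=1/(6L)$.
Since $0\le g\le G$, Fact~\ref{fact:bonami} gives
\[
 \frac1m\sum_U\tau^{|U|}\widehat g_{J,z}(U)^2\le\frac{(G^\tau m)^{2/(1+\tau)}}m\le G^{2\tau}m^{(1-\tau)/(1+\tau)} .
\]
Here $G^{2\tau}\le2$ by Lemma~\ref{lem:density}, and $\Ex m=\nu(g)\le1$.
By concavity, the right side has expectation at most $2$.
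As $(K+3)/k\le\tau$, multiplying \eqref{eq:cs} by $k^{-|U|}$ and summing over $U$ proves the lemma.
\end{proof}

\subsection{Analysis of the main algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the analysis, generate all $k$ pools even if Line~\ref{line:abort} stops the algorithm.
Let $\hat\nu_b$ be the empirical distribution of $X_b(0),\dots,X_b(M-1)$, and let $\hat\nu$ be the product of the $\hat\nu_b$.
By the definition of the lists,
\[
 W:=(\eta_1*\dots*\eta_k)(\le T)=\sum_{x\in\Omega}\frac{\hat\nu(x)}{\nu(x)}=Z\big(\hat\nu(g)+\hat\nu(g')\big).
\]

We first show that $W$ is close to $Z$.
Fix the blocks.
By Theorem~\ref{thm:pool}, the $\hat\nu_b$ are independent $\gamma$-estimates of the $\nu_b$, where $\gamma=3L/M\le1$.
Apply Lemma~\ref{lem:tensor} with the blocks as coordinates.
The mean of $\hat\nu(g)$ is $\nu(g)$, whatever the blocks are.
Separating the components on one block from those on at least two, we get
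\[
 \Var\big(\hat\nu(g)\mid V_1,\dots,V_k\big)\le\gamma\sum_{b=1}^k\ \sum_{\emptyset\ne U\subseteq V_b}\widehat g(U)^2+\gamma^2\norm g^2 .
\]
Now average over the blocks.
We have $\Pr[U\subseteq V_b]=k^{-|U|}$ and $\norm g^2\le G\nu(g)\le G$.
By Lemma~\ref{lem:noise} and the choice of $M$, which also gives $M^2\ge10^{14}L^{10}n\eps^{-2}$,
\[
 \Var\hat\nu(g)\le2k\gamma+G\gamma^2=\frac{480L^5}M+\frac{9\cdot2^{16}nL^3}{M^2}\le\frac{\eps^2}{10^4}.
\]
By Chebyshev's inequality, $|\hat\nu(g)-\nu(g)|\le\eps/10$ with probability at least $0.99$.
By Lemma~\ref{lem:density} and Markov's inequality, $\hat\nu(g')\le\eps/10$ with probability at least $0.99$.
Since $1-\eps/1000\le\nu(g)\le1$, these two events imply $W\in(1\pm\eps/4)Z$.

Next we consider Line~\ref{line:abort}, again with the blocks fixed.
For $x\sim\nu_b$, the variable $\ln\nu_b(x)$ is a sum of at most $n$ independent terms.
By \eqref{eq:rbounds}, each term lies in an interval of length $|\ln\frac{1-r_i}{r_i}|\le\ln(nL^2)\le2L$.
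So $\ln\nu_b(x)$ differs from its mean by more than $\Lambda$ with probability at most $2e^{-2L^2}$.
Since $\hat\nu_b$ is unbiased, the expected number of such samples in all pools is at most $2kMe^{-2L^2}<0.01$.
Here we used $M\le2\cdot10^7L^54^L$ and $L\ge10$.
So with probability at least $0.99$, the masses within each list differ by a factor at most $e^{2\Lambda}$, and the algorithm does not stop early.

Whenever \textsf{ApproxCount} is called, Lemma~\ref{lem:count} applies with $\Gamma=3\Lambda+\ln M=\tO(\sqrt n)$.
Its output lies in $(1\pm\eps/4)W$ with probability at least $0.99$.
Altogether, with probability at least $0.96$, the output lies in $(1\pm0.6\eps)Z$.

Sorting and computing $\nu$ take time $\tO(n)$.
The $k$ calls to \textsf{Sample} take time $O(kM\log^2n)$, and \textsf{ApproxCount} takes time $\tO(kM+k^4\Gamma^2+k\eps^{-2})$.
Since $k=O(L^4)$, $M=O(L^5(n+\eps^{-2}))$ and $\Gamma^2=\tO(n)$, the total is $\tO(n+\eps^{-2})$ in the worst case.
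\end{proof}

\appendix
\section{Numerical details}\label{app:num}

We first explain how to obtain \eqref{eq:lambda} and \eqref{eq:r}.
Put $a_i=w_i/T\in(0,1]$ and
\[
 \psi(\theta):=\ln\Phi(\theta/T)=\theta+\sum_i\ln(1+e^{-\theta a_i}).
\]
The function $\psi$ is convex, with $|\psi'|\le n$ on $[0,\infty)$.
As $\psi(\theta)\ge\theta$ and $\psi(0)=n\ln2$, it has a minimizer in $[0,n]$.
Bisect this interval, evaluating $\psi'$ at each midpoint with additive error at most $1/n$.
If the computed value has absolute value at most $1/n$, stop.
Then $|\psi'(\theta)|\le2/n$, so $\psi(\theta)\le\min\psi+2$ by convexity.
Otherwise the computed sign is correct, and we keep the half that contains the minimizer.
After $\lceil2\log_2n\rceil$ steps the interval has length at most $1/n$, and its midpoint satisfies $\psi(\theta)\le\min\psi+1$.
Set $\lambda=\theta/T$.

The number $\theta$ is a dyadic rational with $O(\log n)$ bits.
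So the class of each item can be computed exactly, and $a_i$ can be computed to $O(L)$ bits, with $O(L)$ additions, subtractions and comparisons of integers.
All exponentials are needed only to $O(L)$ bits.
To get $r_i$, compute $q_i+1/(L^2h_i)$ within $1/(2M)$, add $1/(2M)$, and round up to a multiple of $1/M$.
The total time is $\tO(n)$.

Positions and run lengths are integers and are kept exactly.
Probabilities and masses are kept as floating-point numbers with $cL$ bits, for a large constant $c$.
Their exponents fit in $O(L)$ bits.
They are obtained from the exact numbers $r_i$ and $1-r_i$ by sums, products and quotients of positive quantities.
In each such expression the accumulated relative error is at most $\mathrm{poly}(n/\eps)\,2^{-cL}$.

This rounding has three effects.
It changes $W$ and $\widehat W$ by a factor $1\pm\eps/100$.
It slightly changes the comparisons in Line~\ref{line:abort} and in \textsf{Coarsen}, and the gaps between $e^{2\Lambda}$ and $e^{3\Lambda}$, and between $(1+1/k)^{2k-1}$ and $e^2$, absorb this.
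It also perturbs each random choice by $\mathrm{poly}(n/\eps)\,2^{-cL}$ in total variation distance, as does using a bounded number of random bits.
For large $c$ these perturbations sum to at most $0.01$.
Hence the output lies in $(1\pm\eps)Z$ with probability at least $0.95$.

\end{document}
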